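\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\theoremstyle{plain}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}
\parskip=\smallskipamount

\begin{document}
\title[Bounded domains and negative curvature]{Bounded domains covering K\"ahler--Einstein manifolds of negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{AMS subject classification: 32Q30, 32Q20, 32Q05}

\begin{abstract}
In every dimension $n\ge2$ there is a bounded domain in $\C^n$ which is not biholomorphic to the ball and which covers a compact K\"ahler--Einstein manifold of negative sectional curvature.
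\end{abstract}
\maketitle

\section{Introduction}

A classical conjecture, recorded in \cite[p.~322]{MS}, asserts that a complete simply connected K\"ahler manifold of negative sectional curvature is biholomorphic to a bounded domain in $\C^n$. A negatively pinched counterexample of dimension three was recently given in \cite{OAI}. That construction does not address universal covers of compact manifolds. Among these, the ball seems to be the only one for which the conjecture has been verified.

Compact negatively curved K\"ahler manifolds other than ball quotients were found by Mostow and Siu \cite{MS}, Deraux \cite{De}, and Stover and Toledo \cite{ST}. The last examples are covers of ball quotients branched along a totally geodesic divisor. Guenancia and Hamenst\"adt \cite{GH} proved that for suitable such covers, in which the divisor has a wide collar, the K\"ahler--Einstein metric itself has negative sectional curvature. They suggested that their examples point to a failure of the conjecture.

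We show that, once the collar is wide enough, these manifolds satisfy the conjecture. Write $B_t\subset\C^n$ for the Euclidean ball of radius $t$ about the origin, and $B=B_1$.

\begin{theoA}
Let $n\ge2$ and $\varepsilon\in(0,1)$. There is a compact K\"ahler--Einstein manifold of dimension $n$ and negative sectional curvature whose universal cover is biholomorphic to a domain $\Omega$ with
\[B_{1-\varepsilon}\subset\Omega\subset B_{1+\varepsilon},\]
and is not biholomorphic to the ball. Infinitely many pairwise non-biholomorphic domains $\Omega$ occur.
\end{theoA}

The main theorem of \cite{GH} gives the curvature assertion and the fact that the universal cover is not the ball. What is new is the realization as a bounded domain. It follows from a statement which involves no group. Call a family $\HH$ of complex hyperplanes of $B$ \emph{$R$-separated} if distinct members are at hyperbolic distance at least $R$. For $m\ge2$ let $X(\HH,m)$ be the simply connected branched covering of $B$ which ramifies to order $m$ at every point above $\HH$, and nowhere else.

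\begin{theoB}
For $n,m\ge2$ and $\varepsilon\in(0,1)$ there is $R=R(n,m,\varepsilon)$ such that for every $R$-separated family $\HH$, the manifold $X(\HH,m)$ is biholomorphic to a domain $\Omega$ with $B_{1-\varepsilon}\subset\Omega\subset B_{1+\varepsilon}$.
\end{theoB}

Thus every Stover--Toledo manifold whose collar is wide enough, in terms of the dimension and the branching order, is covered by a bounded domain. We do not know whether the condition on the collar can be dropped or made independent of $m$. The conjecture for general compact manifolds, including those of \cite{MS,De}, remains open.

\medskip\noindent
{\bf Relation to earlier work.}
The familiar bounded domains with compact quotients are the symmetric domains and the fibered domains obtained from simultaneous uniformization \cite{Gr}; see the introduction of \cite{BG} for dimension two. To our knowledge, none of them except the ball is known to cover a compact K\"ahler manifold of negative sectional curvature. The domains of Theorem~A are not symmetric, so they are not convex \cite{Fra} and their boundary is not $C^{1,1}$ \cite{Zi}. Negatively curved metrics on the branched covers were studied in \cite{Zh,GH,LM}, and the state of the noncompact problem is reviewed in \cite{Xia}.

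As in \cite{MS,GH}, the local model near the branch locus is the Thullen domain $\{|s|^{2m}+|w|^2<1\}$. Removing branch points one scale at a time is in the spirit of Koebe's square root method in one variable. Our correction step is a uniform version, adapted to branched covers, of the stability of strictly pseudoconvex domains under deformation \cite{Ha}. Related gluing arguments appear in \cite{Fo,DFW}.

\medskip\noindent
{\bf Strategy of proof.}

\emph{Step 1. Thickenings.} We approximate $X(\HH,m)$ by finite branched covers of $B$, ramified only along the hyperplanes visible at a given scale. Each of them is continued a little beyond the sphere at infinity, by an amount comparable to that scale.

\emph{Step 2. Surgery.} A hyperplane much smaller than the current scale fits into a cap of the thickening, together with the Thullen domain which branches along it. We insert these domains and pass to a much thinner thickening. Seen at the old scale, this is a small deformation of the complex structure.

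\emph{Step 3. Correction.} Weighted $L^2$ estimates turn the inclusion of the new thickening in the old one into a holomorphic embedding. The estimates do not depend on the number of steps already made.

\emph{Step 4. The limit.} The first thickening is a Euclidean ball. Composing the embeddings gives a bounded sequence of injective maps, and a limit embeds $X(\HH,m)$.

\section{Thickened branched covers of the ball}

Fix $n,m\ge2$. The letter $C$ denotes positive constants depending only on $n$ and $m$. The construction has a single parameter $L$, assumed large in terms of $n$ and $m$ whenever necessary. Put
\[\eta=e^{-L/2},\qquad T=L^2,\qquad R=3L^2,\]
and fix a nonempty $R$-separated family $\HH$. We regard $B$ as a subset of $\PP^n$ and the members of $\HH$ as projective hyperplanes. Distances between them refer to their intersections with $B$.

\subsection{Siegel charts and plaques}
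Write $z=(z_1,w)\in\C\times\C^{n-1}$, $dd^c=\frac i2\partial\bar\partial$ and $\omega_B=-dd^c\log(1-|z|^2)$. The hyperbolic distance satisfies
\begin{equation}\label{dist}
1-|z|^2\le4e^{-2\dist(0,z)}.
\end{equation}
A \emph{Siegel chart} of $\PP^n$ is an affine chart of the form
\begin{equation}\label{siegel}
(Z,W)=\Big(\delta^2\,\frac{1+z_1}{1-z_1},\ \frac{\delta w}{1-z_1}\Big),\qquad\delta>0,
\end{equation}
where the ball coordinates $z$ may first be changed by an element of $\mathrm{PU}(n,1)$. Every Siegel chart can be written in this way with any prescribed $\delta$. In such a chart $B=\{q<0\}$ and $\omega_B=-dd^c\log(-q)$, where
\[q=|W|^2-\re Z=\delta^2\,\frac{|z|^2-1}{|1-z_1|^2}.\]
The \emph{dilations} $(Z,W)\mapsto(\lambda^{-2}Z,\lambda^{-1}W)$ and the \emph{translations}
\[(Z,W)\mapsto(Z-2\langle W,a\rangle+|a|^2+it,\ W-a),\qquad a\in\C^{n-1},\ t\in\mathbb R,\]
take Siegel charts to Siegel charts. Translations preserve $q$. A hyperplane is \emph{vertical} if its equation does not involve $Z$, that is, if it contains the one point of $\partial B$ which the chart misses. We denote Euclidean balls in a Siegel chart by $Q_t(x)$, and put $Q_t=Q_t(0)$.

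A Siegel chart lifts to linear coordinates on $\C^{n+1}$ in which the Hermitian form defining $B$ takes the value $q$ on $(1,Z,W)$. The first of these coordinates is a frame $e$ of $\mathcal O(1)$ over the chart. The transition matrix between two charts has determinant of modulus one.

A \emph{round set} is the image of a Euclidean ball under a projective transformation. The intersection of two round sets is connected, since its intersection with any complex line is an intersection of two round discs in $\PP^1$.

Let $\pi:E\to\PP^n$ be a holomorphic map from an $n$-dimensional manifold, and let $O$ be round. An open set $P\subset E$ is a \emph{plaque} over $O$ if $\pi|_P$ is either a biholomorphism onto $O$, or the cyclic cover
\[\{(x,t)\in O\times\C:\ t^m=\ell(x)\}\to O,\]
where $\ell$ is an affine equation of a member of $\HH$ meeting $O$. In the second case this member is the \emph{branch hyperplane}. The components of the part of $P$ above a smaller round set are again plaques. On a plaque we write $q$ for $q\circ\pi$, and likewise for other functions on the base. Unless stated otherwise, $C^k$ norms are taken in the base coordinates, and inequalities between forms are meant off the ramification locus.

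A holomorphic map $\pi:X\to B$, with $X$ connected, is a \emph{branched covering} if all components of the preimage of any hyperbolic ball of radius one are plaques. Such a ball meets at most one member of $\HH$, whose complement in it has cyclic fundamental group. Hence a proper map is a branched covering if locally it is biholomorphic or of the form $(t,x')\mapsto(t^m,x')$, with $\{t=0\}$ lying above $\HH$.

A branched covering is \emph{fully ramified} if it ramifies at every point above $\HH$. The normalized fiber product of two fully ramified coverings is an unramified covering of each. So there is at most one which is simply connected, and this is $X(\HH,m)$.

\subsection{Thickenings}
In the next definition $C_0\ge3$ is a constant depending only on $m$. It is fixed in Lemma~\ref{model}.

\begin{definition}
A \emph{thickening} consists of a complex $n$-manifold $E$, a holomorphic map $\pi:E\to\PP^n$ and a smooth function $\rho:E\to\mathbb R$ with the following properties.
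\begin{enumerate}
\item[(A1)] The set $\{\rho\le3\}$ is compact. The set $U=\{\rho<0\}$ is homeomorphic to $B$, and $\pi:U\to B$ is a proper branched covering.
\item[(A2)] If $|\rho(p)|\le3$, there are a Siegel chart and a plaque $P\ni p$ over $Q_{10}$ such that $\pi(p)=(Z_0,0)$ with $Z_0$ real, the branch hyperplane (if any) is vertical, and
\[\rho=e^\theta q\quad\text{on }P,\qquad\|\theta\|_{C^2(Q_{10})}\le\eta.\]
\item[(A3)] On $U$ the function $\Phi=-\log(-\rho)$ satisfies
\[\tfrac12\pi^*\omega_B\le dd^c\Phi\le C_0\pi^*\omega_B,\qquad|d\Phi|_{\pi^*\omega_B}\le C_0.\]
\item[(A4)] We have $\rho\ge-e^{-2L}$ at every point of $U$ above $\HH$ at which $\pi$ is unramified.
\end{enumerate}
\end{definition}

Property (A2) will always be obtained by rescaling.

\begin{lemma}\label{zoom}
Let $M\ge1$. Let $P\ni p$ be a plaque over $Q_{1/M}(x)$, where $x=\pi(p)$ and $|x|\le M$, with vertical branch hyperplane if any. Suppose that on $P$
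\[\rho=\Lambda e^\theta q,\qquad\|\theta\|_{C^2}\le M,\qquad|\rho(p)|\le3,\]
with a constant $\Lambda\ge e^{2L}/M$. If $L$ is large in terms of $M$, then {\rm(A2)} holds at $p$, with a plaque contained in $P\cap\{\rho<200\}$.
\end{lemma}

\begin{proof}
A translation with coefficients bounded in terms of $M$ moves $x$ to $(-q(x),0)$. Then dilate by $\lambda$, where $\lambda^2\Lambda e^{\theta(x)}=1$, so that $\lambda\le C(M)e^{-L}$. Both operations preserve verticality. In the new chart $\rho=e^{\theta-\theta(x)}q$ and $|x|\le3$. The new ball $Q_{10}$ lies within $C(M)\lambda$ of $x$ in the old chart, and on it $\|\theta-\theta(x)\|_{C^2}\le C(M)\lambda\le\eta$. Finally $q\le110$ on $Q_{10}$.
\end{proof}

\begin{lemma}\label{start}
Choose ball coordinates whose origin has distance at least $R/2$ from every member of $\HH$. Then $\rho_0=e^{2T}(|z|^2-1)$ and $E_0=\{\rho_0<200\}\subset\C^n$, with the inclusion into $\PP^n$, form a thickening.
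\end{lemma}

\begin{proof}
Any point at distance $R/2$ from one member of $\HH$ can serve as origin. Properties (A1) and (A3) are clear. For (A2), rotate $p$ close to $(-1,0)$ and apply Lemma~\ref{zoom} with $\Lambda=e^{2T}$. By \eqref{dist} we have $-\rho_0\le4e^{2T-R}$ on $\HH$, which gives (A4).
\end{proof}

\subsection{Bounded geometry}
Fix a smooth function $\Theta$ on $\mathbb R$ with $\Theta'>0$, $\Theta''>0$, and $\Theta(t)=-\log(-t)$ for $t\le-1$. For a thickening $(E,\pi,\rho)$ put
\[\phi=\Theta(\rho),\qquad\omega=dd^c\phi.\]

\begin{lemma}\label{geometry}
There is $r_0=r_0(n,m)>0$ such that every thickening has the following properties.
\begin{enumerate}
\item For every $p$ with $\rho(p)\le3$ there are a Siegel chart with $|\pi(p)|\le4$ and a plaque containing $p$ over $Q_{r_0}(\pi(p))$ on which
\begin{equation}\label{compare}
C^{-1}\pi^*\omega_{\rm euc}\le\omega\le C\pi^*\omega_{\rm euc},\qquad|d\phi|_\omega\le C.
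\end{equation}
These inequalities also hold on the plaques of {\rm(A2)}.
\item Consider two plaques satisfying \eqref{compare}, each with base in $Q_{10}$ for its own chart. Suppose they share a point whose image is at distance at least $t$ from the boundary of each base. Then the transition matrix is bounded in terms of $n,m,t$. Near that point, the same is true of the derivatives of order at most four of the transition map and of $\log|e/e'|$, where $e,e'$ are the two frames.
\item The sets $\{\rho<a\}$, $-2\le a\le1$, are connected and simply connected.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The form
\[dd^c\Theta(q)=\Theta'(q)\,dd^c|W|^2+\Theta''(q)\,\tfrac i2\partial q\wedge\bar\partial q\]
is positive definite on $\overline Q_{10}$. On a plaque of (A2), $\omega$ differs from it by $O(\eta)$. If $\rho(p)<-3$, choose a chart with $\pi(p)=(1,0)$. By (A1) there is a plaque over $Q_{r_0}(\pi(p))$ containing $p$. By (A3) it lies in $\{\rho\le-1\}$ if $r_0$ is small, and then \eqref{compare} follows from (A3).

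(2) Both plaques contain the $\omega$-ball of radius $t/C$ about the point. Hence the transition map $x\mapsto g\cdot x$ is uniformly bi-Lipschitz on a Euclidean ball of radius $t/C$. Write $g(1,x)=\lambda(x)(1,g\cdot x)$. The complex Jacobian of the transition map has modulus $|\lambda|^{-n-1}$, so $|\lambda|^{\pm1}$ is bounded on this ball. Therefore $g$ is bounded. The rest follows from the Cauchy estimates.

(3) On a plaque of (A2), $Z$ is part of a holomorphic coordinate system, because the branch hyperplane is vertical. Also $\partial\rho/\partial\re Z\ne0$. So $\rho$ has no critical point in the compact set $\{|\rho|\le3\}$, and the sets in question are homotopy equivalent to $U$.
\end{proof}

We write $\dist_\omega$ for the length metric of $\omega$ on the union of the plaques in (1).

\section{Surgery along small hyperplanes}

Let $(E,\pi,\rho)$ be a thickening and put $V=\{\rho<3\}$. In this section we construct a new thickening, at a scale which is finer by the factor $e^{-T}$.

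\subsection{Caps}
A \emph{pending component} is a connected component $Y$ of $U\cap\pi^{-1}(H)$, $H\in\HH$, along which $\pi$ is unramified. Its \emph{size} is $\delta_Y=\sup_Y\sqrt{-\rho}$. By (A4) we have $\delta_Y\le e^{-L}$. We call $Y$ \emph{large} if $\delta_Y\ge e^{-T+L}$, \emph{small} if $\delta_Y\le e^{-T-L}$, and \emph{medium} otherwise.

\begin{lemma}\label{caps}
Let $Y$ be a large or medium component above $H$. There are a Siegel chart and an unbranched plaque $P_Y\supset Y$ over $Q_9$ such that
\[H=\{Z=\delta^2\},\qquad\tfrac12\delta_Y\le\delta\le2\delta_Y,\qquad\rho=e^\theta q,\qquad\|\theta\|_{C^2}\le C\eta.\]
The \emph{caps} $\mathcal C_Y=\{x\in P_Y\cap V:|Z|\le2\}$ are closed in $V$, pairwise disjoint and finite in number.
\end{lemma}

\begin{proof}
Take $p\in Y$ and the plaque given by (A2), so that $\pi(p)=(Z_0,0)$ with $Z_0>0$. The set $H\cap B\cap Q_{10}$ is convex, and paths in it starting at $\pi(p)$ lift to $Y$. So $-q\le2e^{-2L}$ on this set.

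In particular $H$ is not vertical, for then it would contain $(1,0)$. Thus $H=\{Z=Z_0+2\langle W,a\rangle\}$ for some $a$. On the segment $W=ta$, $0\le t\le1$, of $H$ we have
\[Z=Z_0+2t|a|^2,\qquad-q=Z_0+(2t-t^2)|a|^2\ge t|a|^2.\]
Hence the segment cannot leave $Q_{10}$, and $|a|^2\le2e^{-2L}$. Translating by $a$ gives $H=\{Z=\delta^2\}$, with $\delta^2=Z_0+|a|^2=\max_{H\cap B}(-q)$. This proves the displayed assertions.

The hyperbolic distance from $(1,0)$ to $H$ is at most $\log(1/\delta)\le T+L+1$. A vertical hyperplane meeting $Q_9$ passes within distance $C$ of $(1,0)$. By separation it is not in $\HH$, so the plaque is unbranched.

On $\mathcal C_Y$ we have $|W|^2\le6$, so $\mathcal C_Y$ is closed in $V$. Suppose it meets $\mathcal C_{Y'}$, where $Y'$ lies above $H'$. By Lemma~\ref{geometry}(2), the points $(1,0)$ of the two charts are at distance at most $C$. Hence $\dist(H,H')\le2T+2L+C<R$, and $H=H'$. The sections of $\pi$ defined by $P_Y$ and $P_{Y'}$ agree near a point. They therefore agree on the connected intersection of their bases, which contains $H\cap B$. So $Y=Y'$. Finally, each cap contains an $\omega$-ball of radius $1/C$, and $\overline V$ is compact.
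\end{proof}

We use $(Z,W)$ as coordinates on $P_Y$. We choose ball coordinates so that \eqref{siegel} holds with the number $\delta$ of Lemma~\ref{caps}. Then $H=\{z_1=0\}$.

\subsection{The local model}
Let $Y$ be large. Define $(s,w)$ in terms of the coordinates on $P_Y$ by
\begin{equation}\label{sw}
Z=\frac{\delta^2}{m}\,\frac{1+s}{1-s},\qquad W=\frac{\delta w}{m(1-s)}.
\end{equation}
The \emph{core} of the cap is the closed set where $2\le|s|\le\infty$. It is contained in $\{|Z|\le2\delta^2\}$. Off the core, let $\Gamma(Z,W)\in\PP^n$ be the point with ball coordinates $(s^m,w)$. This holomorphic map branches to order $m$ along $H$. Substituting $s=(mZ-\delta^2)/(mZ+\delta^2)$ in \eqref{siegel} shows that when $\delta^2/Z$ is small,
\begin{equation}\label{Gamma}
\Gamma(Z,W)=\big(Z\,a(\delta^2/Z),\ W\,b(\delta^2/Z)\big).
\end{equation}
Here $a,b$ are holomorphic near $0$, depend only on $m$, and satisfy $a(0)=b(0)=1$.

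Choose a smooth convex nondecreasing function $h$ with $h(t)=t$ for $t\ge-2$ and $h$ constant for $t\le-4$. For $|s|\le2$, $s\ne1$, put
\[\kappa(s)=\begin{cases}h\big(\log|ms(1-s)|^2\big)&\text{if }|s|\le\frac12,\\ \log|ms(1-s)|^2&\text{if }|s|\ge\frac12.\end{cases}\]
The two formulas agree near $|s|=\frac12$. The function $\kappa$ is smooth, subharmonic and constant near $0$. Moreover $\kappa-\log|1-s|^2$ extends smoothly to $\{|s|\le2\}$. Off the core define
\[\rho_*=\delta^2e^{-\kappa(s)}\big(|s|^{2m}+|w|^2-1\big).\]

\begin{lemma}\label{model}
\begin{enumerate}
\item When $\delta^2/Z$ is small, $\rho_*=e^{\theta_*}\,q\circ\Gamma$, where $\theta_*$ is a fixed harmonic function of $\delta^2/Z$ vanishing at $0$.
\item We have $q\le C\max(\rho_*,0)$. If $|s|\ge\frac32$, then $\rho_*\ge\delta^2/C$.
\item There is $C_0=C_0(m)\ge3$ such that the pair $(\Gamma,\rho_*)$ satisfies the inequalities of {\rm(A3)} on $\{\rho_*<0\}$.
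\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the function is $\theta_*=\log\big|(1-s^m)/(ms(1-s))\big|^2$. For (2), use \eqref{sw} and Bernoulli's inequality:
\[q=\frac{\delta^2\big(|w|^2+m|s|^2-m\big)}{m^2|1-s|^2}\le\frac{\delta^2\big(|w|^2+|s|^{2m}-1\big)}{m^2|1-s|^2}=\frac{e^{\kappa}}{m^2|1-s|^2}\,\rho_*.\]
The second assertion of (2) is immediate.

For (3), we have $-dd^c\log(-\rho_*)=\Gamma^*\omega_B+dd^c\kappa$. The form $dd^c\kappa$ is semipositive and supported in a compact subset of $\{0<|s|\le\frac12\}$. On the support of $d\kappa$, with $z_1=s^m$,
\[|d\kappa|\le C\frac{|ds|}{1-|s|}\le C\frac{|dz_1|}{1-|z_1|^2}.\]
The last form has bounded hyperbolic norm, by the Schwarz lemma. Since $|d\log(1-|z|^2)|_{\omega_B}\le2$, the bounds follow.
\end{proof}

\subsection{The new thickening}
We modify the complex structure $J$, the map $\pi$ and the function $\rho$ on $V$. The new objects $J'$, $\pi'$, $\rho'$ agree with the old ones outside the sets $\mathcal C_Y\cap\{|Z|<1\}$.

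\emph{Large components.} Fix a smooth function $\xi(Z)$ with values in $[0,1]$, equal to $1$ near $\{|Z|\le\frac12\}$ and supported in $\{|Z|<1\}$. On the cap, off the core, put
\begin{align*}
\pi'&=\Gamma,&\rho'&=\rho_*&&\text{for }|Z|\le\tfrac12,\\
\pi'&=\id+\xi\,(\Gamma-\id),&\rho'&=e^{\xi\theta_*+(1-\xi)\theta}\,q\circ\pi'&&\text{for }|Z|\ge\tfrac14.
\end{align*}
The definitions agree on the overlap. By \eqref{Gamma},
\begin{equation}\label{close}
\|\pi'-\id\|_{C^4}\le C\delta^2\le Ce^{-2L}\qquad\text{on }\mathcal C_Y\cap\{|Z|\ge\tfrac14\}.
\end{equation}
On this set let $J'$ be the pullback by $\pi'$ of the standard complex structure. It equals $J$ outside
\[A_Y=\mathcal C_Y\cap\{\tfrac12\le|Z|\le1\},\]
and we extend it by $J$. Thus $J'$ is an integrable complex structure on all of $V$, cores included. The map $\pi'$ is $J'$-holomorphic off the cores.

\emph{Medium components.} These are too small for surgery now, but would violate (A4) at the next scale. We postpone them by changing $\rho$ alone. Fix a smooth $\zeta:\mathbb R\to[0,1]$, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. On the cap put
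\[\rho'=e^{-\beta}\rho,\qquad\beta(Z)=4L\,\zeta\big(T^{-1}\log(1/|Z|)\big).\]
Then $\beta=4L$ for $|Z|\le e^{-T}$, in particular on $Y$. Since $T=L^2$,
\begin{equation}\label{beta}
|D^k\beta|\le CL^{-1}|Z|^{-k}\qquad(k=1,2).
\end{equation}

Finally put $\widehat\rho=e^{2T}\rho'$. Let $\widehat E$ be the set of points of $V$, off the cores, where $\widehat\rho<200$. We give it the complex structure $J'$.

\begin{proposition}\label{surgery}
The triple $(\widehat E,\pi',\widehat\rho)$ is a thickening, and $\widehat E\subset\{\rho\le\frac14\}$. On $\{\rho\le-2\}$ we have $J'=J$, $\pi'=\pi$ and $\widehat\rho=e^{2T}\rho$.
\end{proposition}

\begin{proof}
The last assertion holds because $\rho>-2$ on $\mathcal C_Y\cap\{|Z|\le1\}$. We check the rest in four claims.

\smallskip\noindent
{\bf Claim 1.} $\widehat E\subset\{\rho\le\frac14\}$, and (A1) holds.

The set $\{\widehat\rho\le200\}$ lies in $\{\rho\le\frac14\}$. This is clear outside the caps. In medium caps it follows from $\beta\le4L$, and in large caps from \eqref{close} and Lemma~\ref{model}(2). The same lemma and $\delta^2\ge e^{-2T+2L}/4$ show that $|s|<\frac32$ on this set in a large cap. So the set does not approach the cores, and it is compact.

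Put $\widehat U=\{\widehat\rho<0\}$. The map $\pi'$ sends $\widehat U$ into $B$ and $\{\widehat\rho=0\}$ into $\partial B$, so $\pi':\widehat U\to B$ is proper. Its only new ramification is along the sets $\{s=0\}$.

The first component of $\Gamma$ has real part $\delta^2(1-|s|^{2m})/|1-s^m|^2$, which has the sign of $\re Z$. Hence in a large cap
\[\widehat U=\{\re Z>0,\ |W|<g(Z)\},\]
where $g$ is continuous and positive and $g(Z)^2=\re Z$ for $|Z|\ge1$. By \eqref{close} and Lemma~\ref{model}(2), all these points do belong to $V$. Rescaling $W$ gives a homeomorphism $U\to\widehat U$. This proves (A1).

\smallskip\noindent
{\bf Claim 2.} (A2) holds.

Let $|\widehat\rho(p)|\le3$. We verify the hypotheses of Lemma~\ref{zoom}, with $M$ depending only on $n$ and $m$. If $p\notin\mathcal C_Y$, then $p$ has $\omega$-distance at least $1/C$ from $\mathcal C_Y\cap\{|Z|\le1\}$. So near $p$ only the modification in a cap containing $p$ matters.

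If $p$ lies in no cap, use its old chart, with $\Lambda=e^{2T}$.

If $p$ lies in a medium cap, dilate the chart of the cap by
\[\lambda=\max(|Z(p)|^{1/2},e^{-T/2}).\]
By \eqref{beta}, the function $\theta-\beta+\beta(p)$ then has bounded $C^2$ norm on a ball of radius $1/C$ about $p$. The constant is $\Lambda=\lambda^2e^{2T-\beta(p)}\ge e^{T-4L}\ge e^{2L}$. In the dilated chart $|Z(p)|\le1$ and $|q(p)|\le C/\Lambda$, so $p$ has bounded coordinates.

Next let $p$ lie in a large cap, with $|Z(p)|\ge K\delta^2$, where $K=K(n,m)$ is large. Dilate source and target by $\lambda=|Z(p)|^{1/2}$. As before, $p$ has bounded coordinates. By \eqref{Gamma}, on a ball of radius $1/C$ about $p$ the map $\pi'$ is $O(1/K)$-close to the identity in $C^3$. This gives an unbranched plaque of definite size. On it $\widehat\rho=\Lambda e^{\theta'}q\circ\pi'$, with $\|\theta'\|_{C^2}\le C$ by Lemma~\ref{model}(1), and $\Lambda=\lambda^2e^{2T}\ge e^{2L}/4$.

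Finally let $p$ lie in a large cap with $|Z(p)|\le K\delta^2$. Then $(s,w)$ lies within $Ce^{-2L}$ of a compact set
\[S=\{|s|^{2m}+|w|^2=1,\ |1-s|\ge1/C\},\]
which depends neither on $\delta$ nor on $L$. Each point of $S$ has a neighborhood which is a plaque for $(s,w)\mapsto(s^m,w)$ over a small ball in a Siegel chart. We take these neighborhoods relatively compact in $\{|s|<2,\ s\ne1\}$. If $s\ne0$ at the point, we take an unbranched plaque. If $s=0$, we choose a chart missing another point of $H\cap\partial B$, so that $H$ is vertical, and a plaque on which $\kappa$ is constant. In both cases $\widehat\rho=\delta^2e^{2T}e^{\theta'}q\circ\pi'$ with a fixed smooth function $\theta'$ on the base.

Finitely many of these plaques cover $S$, which gives a uniform $M$. They lie in $V\cap\{|Z|\le\frac12\}$, because $|Z|\le C\delta^2$ and $|W|\le C\delta$ on them. Again $\Lambda=\delta^2e^{2T}\ge e^{2L}/4$.

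\smallskip\noindent
{\bf Claim 3.} (A3) holds.

The property is unaffected by multiplying $\rho$ by a constant. It is therefore inherited outside the caps, and it holds by Lemma~\ref{model}(3) where $\rho'=\rho_*$. Elsewhere
\[-\log(-\rho')=-\log(-q)\circ\pi'-\theta',\]
where $\theta'=\xi\theta_*+(1-\xi)\theta$ or $\theta'=\theta-\beta$. On bounded subsets of $\{q<0\}$ we have $\omega_{\rm euc}\le C\omega_B$. Also $dZ/Z$ has bounded hyperbolic norm, since $\re Z>0$ on $B$. By Lemma~\ref{caps}, Lemma~\ref{model}(1) and \eqref{beta}, the hyperbolic norms of $d\theta'$ and $dd^c\theta'$ are at most $C/L$. As $|d\log(-q)|_{\omega_B}=2$ and $C_0\ge3$, the claim follows.

\smallskip\noindent
{\bf Claim 4.} (A4) holds.

Let $p\in\widehat U$ be an unramified point of $\pi'$ above $H'\in\HH$. If $p$ lies in no cap, it belongs to a small pending component, so $-\widehat\rho(p)\le e^{-2L}$.

Let $p\in\mathcal C_Y$, with $Y$ above $H$. Suppose first that $H'=H$. In a large cap, all points of $\widehat U$ above $H$ have $s=0$ and are ramified. So $Y$ is medium and $p\in Y$. Then $-\widehat\rho(p)\le e^{2T-4L}\delta_Y^2\le e^{-2L}$.

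Suppose now that $H'\ne H$. Let $z$ be the ball coordinates of $\pi'(p)$. Since $0\in H$, \eqref{dist} gives $1-|z|^2\le4e^{-2R}$. Where $\rho'=\rho_*$ we have $|1-s|\ge\delta^2/C$, and elsewhere in the cap $|1-z_1|\ge\delta^2/C$. In both cases $-\rho'(p)\le C\delta^{-2}(1-|z|^2)$. Hence
\[-\widehat\rho(p)\le Ce^{4T+2L-2R}\le e^{-2L}.\qedhere\]
\end{proof}

\section{Analysis of the deformed complex structure}

We keep the notation of the previous section. The inclusion $\widehat E\to E$ is holomorphic outside the sets $A_Y$, and almost holomorphic on them. We now correct it.

\begin{proposition}\label{correction}
There is an injective holomorphic map $f:\widehat E\to E$ such that $\dist_\omega(f(x),x)\le C/|\rho(x)|$ whenever $\rho(x)\le-2$.
\end{proposition}

The problem becomes linear if one corrects the homogeneous coordinates of $\pi$. Let $\mathcal L=\pi^*\mathcal O(1)$ on $V$, and let $\sigma$ be the section of $\mathcal L\otimes\C^{n+1}$ with $[\sigma]=\pi$. In a Siegel chart, $\sigma=(1,Z,W)\,e$.

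Make $\mathcal L$ a $J'$-holomorphic bundle by declaring the frame $e_Y$ of each large cap to be holomorphic on that cap. This agrees with the old structure outside the $A_Y$. From now on $\bar\partial$ and $dd^c$ refer to $J'$, while $\omega$ keeps its meaning. The letter $Y$ runs over the large components. By \eqref{close},
\begin{equation}\label{data}
\bar\partial\sigma=\sum_Yv_Y,\qquad\operatorname{supp}v_Y\subset A_Y,\qquad\bar\partial v_Y=0,\qquad\|v_Y\|_{C^2}\le Ce^{-2L},
\end{equation}
where the norm is taken in the chart of the cap.

Let $\Sigma$ be the ramification locus of $\pi$ in $V$. On $V\setminus\Sigma$ the form $\omega'=dd^c\phi$ is K\"ahler for $J'$. By \eqref{close} its metric is within a factor of two of that of $\omega$.

\subsection{Weights}
For $p$ with $\rho(p)\le1$ and $t\le r_0$, let $P_p(t)$ be the plaque containing $p$ over $Q_t(\pi(p))$, in the chart of Lemma~\ref{geometry}(1). It contains the $\omega$-ball of radius $t/C$ about $p$. Its diameter is at most $Ct$, and its volume is comparable to $t^{2n}$.

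Fix $r>0$, small in terms of $n$ and $m$. A maximal $r/C$-separated subset $\{p_j\}$ of $\{\rho\le1\}$ yields plaques $P_j(t)=P_{p_j}(t)$ with the following properties.
\begin{enumerate}
\item[(a)] The $P_j(r)$ cover $\{\rho\le1\}$, and each $P_j(4r)$ meets at most $C$ others.
\item[(b)] Each $P_j(4r)$ lies in $V$. It lies in $\{\rho<1\}$ if $P_j(r)$ meets $\{\rho\le\frac12\}$; we then call $j$ \emph{inner}.
\item[(c)] If $P_j(4r)$ meets $A_Y$, it lies in $\mathcal C_Y\cap\{|Z|>\frac14\}$.
\end{enumerate}
Call a function \emph{controlled} on $P_j(3r)$ if its derivatives of order at most two, including order zero, are bounded by $C$ in the base coordinates at all points of $\{\rho\le1\}\setminus\Sigma$. Its $dd^c$ then lies between $\pm C\omega'$.

Pull back standard cutoff functions to the plaques $P_j(2r)$ and divide by their sum. By (a) and Lemma~\ref{geometry}(2), this gives a partition of unity $\chi_j$ on $\{\rho\le1\}$, with $\operatorname{supp}\chi_j\subset P_j(2r)$, whose members are controlled on every plaque. We use it to build three weights.

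\emph{A background metric.} Let $e_j$ and $dV_j$ be the frame and the Euclidean volume form of the $j$-th chart. For a section $u$ of $\mathcal L$ put
\[\mu_j(u)=|u/e_j|^2\,dV_j,\qquad\mu=\prod_j\mu_j^{\chi_j}.\]
By Lemma~\ref{geometry}(2), $\log(\mu/\mu_j)$ is controlled on $P_j(3r)$. If $P_j(4r)$ meets no $A_Y$, then $e_j$ and the base coordinates are $J'$-holomorphic. Otherwise $e_Y$ and the components of $\pi'$ are, by (c). In either case, \eqref{close} shows that $\mu(u)=|u|^2e^{-\varphi_0}dV$ in a $J'$-holomorphic frame and coordinates, with $\varphi_0$ controlled.

\emph{A weight singular along $\Sigma$.} If $P_j(4r)$ is branched, let $\ell_j$ be an affine equation of its branch hyperplane with unit gradient. Otherwise put $\ell_j=1$. By \eqref{compare}, $|\ell_j|$ is comparable to $\min(1,\dist_\omega(\cdot,\Sigma))$ on $P_j(\frac72r)$. So on the overlap of two such plaques, $\ell_j/\ell_k$ is a rational function of the base coordinates which is bounded above and below. The Cauchy estimates now show that
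\[\psi=\sum_k\chi_k\log|\ell_k|^2\]
differs on $P_j(3r)$ from $\log|\ell_j|^2$ by a controlled function.

\emph{A weight measuring distance.} Join $j$ and $k$ by an edge if $P_j(3r)$ meets $P_k(3r)$. This graph has valence at most $C$, and it is connected by Lemma~\ref{geometry}(3). Let $\nu(Y,j)$ be the graph distance from $j$ to the set of indices $k$ for which $P_k(3r)$ meets $A_Y$. Put
\[\tau_Y=\sum_k\nu(Y,k)\chi_k.\]
Then $\tau_Y=0$ on $A_Y$, and $\tau_Y-\nu(Y,j)$ is controlled on $P_j(3r)$.

By (a), (c) and Lemma~\ref{geometry}(2), there is $C_1=C_1(n,m)\ge1$ with two further properties. For each $j$, at most $C_1^{\nu+1}$ components $Y$ have $\nu(Y,j)=\nu$. For each of them, the transition matrix between the chart of $\mathcal C_Y$ and the $j$-th chart has norm at most $C_1^{\nu+1}$.

\subsection{Solving the $\bar\partial$-equation}
We use H\"ormander's estimate in the following form. It is \cite[Chapter VIII, Theorem 6.1]{Dem}, applied to $(n,1)$-forms with values in $\mathcal L\otimes K_D^{-1}$.

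\begin{theorem}\label{hormander}
Let $D$ be a Stein manifold with a K\"ahler form $\omega'$, and let $\mathcal L$ be a holomorphic line bundle on $D$. Let $\widetilde\mu$ be a smooth Hermitian metric on $\mathcal L$ with values in volume forms. Write $\widetilde\mu(u)=|u|^2e^{-\varphi}dV$ in holomorphic frames and coordinates, and assume $dd^c\varphi\ge\omega'$. Then every square integrable $\bar\partial$-closed $\mathcal L$-valued $(0,1)$-form $v$ equals $\bar\partial u$ for some $u$ with
\[\int_D|u|^2e^{-\varphi}dV\le C\int_D|v|^2_{\omega'}e^{-\varphi}dV.\]
\end{theorem}

\begin{proof}[Proof of Proposition \ref{correction}]
Let $D=\{\rho<1\}\setminus\Sigma$, with the complex structure $J'$. For large $N$, the function
\[-\log(\Theta(1)-\phi)+N\phi-\psi\]
is a strictly plurisubharmonic exhaustion of $D$. So $D$ is Stein.

Define $N'$ by $e^{N'/2}=2C_1^2$. Then choose $N\ge2$ so large that each of the metrics
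\[\widetilde\mu_Y=e^{-N\phi-2\psi+N'\tau_Y}\mu\]
satisfies the hypothesis of Theorem~\ref{hormander}. Both $N$ and $N'$ depend only on $n$ and $m$.

On $A_Y\cap D$ we have $\tau_Y=0$, and $\phi,\psi\ge-C$. Apply Theorem~\ref{hormander} to the $n+1$ components of $v_Y$ in the linear coordinates of the cap. By \eqref{data} we get a solution of $\bar\partial u_Y=v_Y$ with
\[\int_D\widetilde\mu_Y(u_Y)\le Ce^{-4L}.\]

Let $j$ be inner, and put $\nu=\nu(Y,j)$ and $\alpha_j=e^{-2L+\phi(p_j)}$. Express $u_Y$ in the frame and the linear coordinates of the $j$-th chart. This costs a factor $C_1^{\nu+1}$. Since $\phi\le\Theta(1)$ on $D$ and $N\ge2$, we obtain
\begin{equation}\label{local}
\int_{P_j(3r)}|u_Y|^2\,|\ell_j|^{-4}\,dV_j\le C\alpha_j^2\,(2C_1)^{-2\nu}.
\end{equation}

We now pass to coordinates on the plaque itself. If $P_j(4r)$ is unbranched, these are the base coordinates. If it is branched, they are $(t,x')$, where $t^m=\ell_j$ and $(\ell_j,x')$ are orthonormal affine coordinates on the base. In these coordinates $P_j(3r)$ contains the $1/C$-neighborhood of $P_j(2r)$. We claim that in these coordinates
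\begin{equation}\label{pointwise}
\|u_Y/\ell_j\|_{C^1(P_j(2r))}\le C\alpha_j\,(2C_1)^{-\nu}.
\end{equation}

In the branched case, $u_Y$ is holomorphic off $\Sigma$, by (c). Since
\[|\ell_j|^{-4}dV_j=m^2|t|^{-2m-2}dV(t,x'),\]
the estimate \eqref{local} bounds the $L^2$ norm of $u_Y/t^{m}$. So this function extends holomorphically across $\Sigma$, and the Cauchy estimates apply.

In the unbranched case, use \eqref{data} and the interior estimate for $\bar\partial$, in the $J'$-holomorphic frame and coordinates described above. If $v_Y$ does not vanish on $P_j(3r)$, then $\nu=0$ and $\alpha_j\ge e^{-2L}/C$. This proves \eqref{pointwise}.

Put $u=\sum_Yu_Y$. Since $\sum_\nu C_1^{\nu+1}(2C_1)^{-\nu}=2C_1$,
\begin{equation}\label{sum}
\|u/\ell_j\|_{C^1(P_j(2r))}\le C\alpha_j\le Ce^{-2L}.
\end{equation}
The section $\sigma-u$ is $J'$-holomorphic on $\{\rho<1\}\setminus\Sigma$ and on all inner plaques $P_j(2r)$.

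Let $x\in P_j(2r)\setminus\Sigma$, with $j$ inner. By \eqref{sum}, the path
\[[0,1]\ni\lambda\longmapsto[\sigma(x)-\lambda u(x)]\]
stays within $C\alpha_j|\ell_j(x)|$ of $\pi(x)$, so it avoids the branch hyperplane. Lift it by $\pi$, starting at $x$, and let $f(x)$ be the endpoint. This definition does not depend on $j$. As $\pi\circ f=[\sigma-u]$, the map $f$ is holomorphic from $J'$ to $J$. On a branched plaque it has the form
\[f(t,x')=\big(t\,(1+g_1)^{1/m},\ x'+g_2\big),\]
where $g_1,g_2$ are holomorphic with $C^1$ norm at most $C\alpha_j$. Hence $f$ extends across $\Sigma$. In all cases
\begin{equation}\label{near}
\|f-\id\|_{C^1(P_j(2r))}\le C\alpha_j
\end{equation}
in the coordinates of the plaque. In particular $f$ is defined on $\widehat E\subset\{\rho\le\frac14\}$, and $\dist_\omega(f(x),x)\le Ce^{-2L+\phi(x)}$. This gives the required bound, since $e^\phi=1/|\rho|$ where $\rho\le-1$.

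Finally, let $f(x)=f(y)$ with $x,y\in\widehat E$ and $x\in P_j(r)$. Then $\dist_\omega(x,y)\le Ce^{-2L}$, so $y\in P_j(2r)$. By \eqref{near}, $|x-y|\le Ce^{-2L}$ in the coordinates of the plaque. So the segment from $x$ to $y$ lies in $P_j(2r)$. Along it $\|Df-I\|<1$, and therefore $x=y$.
\end{proof}

\section{Uniformization of the manifolds of Stover and Toledo}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem B]
The case of empty $\HH$ is trivial. Otherwise take $L$ large in terms of $n$, $m$ and $\varepsilon$, and $R=3L^2$. Start from the thickening $E_0$ of Lemma~\ref{start}, and apply Propositions~\ref{surgery} and~\ref{correction} repeatedly. We obtain thickenings $(E_k,\pi_k,\rho_k)$ and injective holomorphic maps $f_k:E_{k+1}\to E_k$.

Put $X_k=\{\rho_k<-2\}$. By Proposition~\ref{surgery}, $X_k$ is an open complex submanifold of $X_{k+1}$, on which $\pi_{k+1}=\pi_k$ and $\rho_{k+1}=e^{2T}\rho_k$. Let $X=\bigcup_kX_k$, with the induced map $\pi:X\to B$.

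\smallskip\noindent
{\bf Claim 1.} $X$ is isomorphic to $X(\HH,m)$.

The manifold $X$ is connected and simply connected, by Lemma~\ref{geometry}(3). Let $x\in X$, and let $O\ni\pi(x)$ be a hyperbolic ball of radius one. By (A1), the component of $\{\rho_k<0\}\cap\pi_k^{-1}(O)$ containing $x$ is a plaque. By (A3), the oscillation of $\log(-\rho_k)$ on it is at most $C$. Since $\rho_k(x)\to-\infty$, this plaque lies in $X_k$ for large $k$. So $\pi$ is a branched covering. It is fully ramified by (A4), and the claim follows from uniqueness.

\smallskip\noindent
{\bf Claim 2.} $X$ is biholomorphic to a domain between $B_{1-\varepsilon}$ and $B_{1+\varepsilon}$.

The maps $F_k=f_0\circ\dots\circ f_{k-1}:X_k\to E_0$ are injective and holomorphic, and $\overline{E_0}\subset B_{1+\varepsilon}$. By Montel's theorem, a subsequence converges locally uniformly to a holomorphic map $F:X\to B_{1+\varepsilon}$.

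The ball $B_{1-\varepsilon/8}$ lies in $X_0$. On it we have $|\rho_j|\ge e^{2T(j+1)}\varepsilon/8$, and the form $\omega$ of $E_j$ equals $\omega_B$. By Proposition~\ref{correction}, $f_j$ moves the points of $B_{1-\varepsilon/4}$ by a Euclidean distance of at most $C\varepsilon^{-1}e^{-2T(j+1)}$. For large $L$, the sum of these numbers over $j\ge0$ is less than $\varepsilon/4$.

Thus the successive images of $\overline B_{1-\varepsilon/2}$ under $f_{k-1},\dots,f_0$ stay in $B_{1-\varepsilon/4}$, and
\[|F-\id|\le\varepsilon/4\qquad\text{on }\overline B_{1-\varepsilon/2}.\]
By degree theory, $F(X)\supset B_{1-\varepsilon}$. In particular, the Jacobian of $F$ is not identically zero. A limit of injective holomorphic maps with this property is injective, by Hurwitz's theorem.
\end{proof}

\subsection{Compact quotients}
We need the following result. The covers are those of Stover and Toledo \cite{ST}, and assertion (2) is \cite[Theorem 1.5]{ST}. The wide collars and assertion (1) are due to Guenancia and Hamenst\"adt \cite[Theorem 3.1, Remark 3.2 and Section 4]{GH}.

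\begin{theorem}[\cite{ST,GH}]\label{known}
Fix $n,m\ge2$. For every sufficiently large $R$ there are
\begin{itemize}
\item a compact ball quotient $M_R$ of dimension $n$,
\item a smooth totally geodesic divisor $D_R\subset M_R$ with normal injectivity radius at least $R$, and
\item a finite map $M_{m,R}\to M_R$ from a compact connected complex manifold, ramified to order $m$ at every point above $D_R$ and unramified elsewhere,
\end{itemize}
such that the following hold.
\begin{enumerate}
\item The manifold $M_{m,R}$ has a K\"ahler--Einstein metric of negative sectional curvature.
\item Its universal cover is not biholomorphic to the ball.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem A]
Fix any $m\ge2$. The lifts of $D_R$ to $B$ form a $2R$-separated family $\HH$. The map $M_{m,R}\to M_R$ lifts to a fully ramified branched covering $\widetilde M_{m,R}\to B$. So $\widetilde M_{m,R}$ is isomorphic to $X(\HH,m)$. For large $R$, Theorems~B and~\ref{known} give the first assertion.

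For the second we use an argument which goes back to Fridman \cite{Fri}. Suppose that only finitely many biholomorphism classes occur. Letting $\varepsilon$ tend to zero, we find a single cover $\Omega=\widetilde M_{m,R}$ and holomorphic embeddings $G_k$ with
\[B_{1-\varepsilon_k}\subset G_k(\Omega)\subset B_{1+\varepsilon_k},\qquad\varepsilon_k\to0.\]
After composing with deck transformations and passing to a subsequence, the points $G_k^{-1}(0)$ converge in $\Omega$.

A bounded domain with a compact quotient is complete Kobayashi hyperbolic. Hence, along a further subsequence, the maps $G_k^{-1}$ converge to a holomorphic map $B\to\Omega$. By Montel's theorem and the maximum principle, we may also assume that the $G_k$ converge to a holomorphic map $\Omega\to B$. The two limits are inverse to each other, which contradicts Theorem~\ref{known}(2). So infinitely many domains occur, already for each fixed branching order $m$.
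\end{proof}

\end{document}
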